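\documentclass[draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,cite}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\newcommand{\xv}{\boldsymbol{x}}
\newcommand{\yv}{\boldsymbol{y}}
\newcommand{\zv}{\boldsymbol{z}}
\newcommand{\sv}{\boldsymbol{\sigma}}
\newcommand{\Xv}{\boldsymbol{X}}
\newcommand{\xb}{\overline{x}}
\newcommand{\zb}{\overline{z}}
\newcommand{\tb}{\overline{t}}
\newcommand{\mb}{\overline{m}}
\newcommand{\xvb}{\overline{\boldsymbol{x}}}
\newcommand{\Xvb}{\overline{\boldsymbol{X}}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}

\begin{document}

\title{The Reliability Function of a Discrete Memoryless Channel Need Not Be Convex or Continuous}
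\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper considers whether the reliability function of a discrete memoryless channel is convex, or at least continuous, at rates above the zero-error capacity. Both questions are answered in the negative. Expurgation by distance enumerators is applied to an ensemble in which the letters of a codeword are coupled along an expander graph, and a matching converse is obtained from a rank bound. It follows that, after scaling the axes, any continuous non-increasing function that eventually vanishes can be approximated, away from zero rate, by the reliability function of a symmetric channel with strictly positive transition probabilities. In particular, the best convex lower bound on the reliability function can be loose by an arbitrarily large factor. Finally, an explicit channel is given whose reliability function jumps between two finite positive values, at a rate strictly between the zero-error capacity and the capacity.
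\end{abstract}

\section{Introduction}\label{sec:intro}

The reliability function $E(R)$ of a discrete memoryless channel (DMC) is the best exponential rate of decay of the error probability among codes of rate $R$. It is infinite below the zero-error capacity, and it is known between the critical rate and the capacity \cite{SGB,Gallager,CK}. In the remaining range it is unknown even for the binary symmetric channel.

In the absence of a formula, one can ask about the shape of the function. The random-coding, expurgated, sphere-packing and straight-line bounds are all convex in $R$, and it is a long-standing question whether $E$ is convex as well. A weaker question is whether $E$ is continuous at all rates above the zero-error capacity.

We show that both properties can fail. Our expurgation step is related to an idea of Scarlett, Peng, Merhav, Martinez and Guill\'en i F\`abregas \cite{SPMMG}: expurgation can be analyzed through distance enumerators for an arbitrary codeword distribution, and enumerator analyses can give more than Gallager's argument does for the same distribution. The resulting exponent depends on the lower tail of the distance between two random codewords, with no Legendre transform taken. It therefore has no reason to be convex when the letters of a codeword are dependent. We construct channels and codeword distributions for which it is far from convex and is also essentially optimal.

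\subsection{System Setup}

A DMC has finite alphabets $\Xc$ and $\Yc$ and transition law $W^n(\yv|\xv)=\prod_{i=1}^nW(y_i|x_i)$. A code consists of $M$ codewords in $\Xc^n$ and a decoding map from $\Yc^n$ to the set of messages. There is no feedback, no input constraint, and no restriction on the decoder. Let $P_e(n,M)$ be the smallest maximal error probability of such a code. For $R>0$, the reliability function is
\begin{equation}
E(R)\triangleq\limsup_{n\to\infty}-\frac1n\log P_e\big(n,\lceil e^{nR}\rceil\big). \label{eq:defE}
\end{equation}
It is non-increasing in $R$. The bounds on $P_e$ behind our two theorems hold for every $n$, so the theorems are unchanged if the limit inferior is used in \eqref{eq:defE}.

We write $C$ for the capacity and $C_0$ for the zero-error capacity. Recall that $C_0=0$ if and only if every two inputs have a common output of positive probability \cite{ShannonZero}. The Bhattacharyya distance is
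\begin{equation}
d(x,\xb)\triangleq-\log\sum_y\sqrt{W(y|x)W(y|\xb)},\qquad d^n(\xv,\xvb)\triangleq\sum_{i=1}^nd(x_i,\xb_i).
\end{equation}

\subsection{Previous Work}

The closest general result to convexity is the straight-line bound of Shannon, Gallager and Berlekamp \cite{SGB}. It states that $E$ lies below any chord joining a low-rate upper bound to the sphere-packing curve. Convexity would allow any two upper bounds to be joined in this way. To the best of our knowledge, neither convexity nor continuity on $(C_0,\infty)$ has previously been proved or refuted for general DMCs. When $C_0>0$, the passage from infinite to finite values at $C_0$ itself is classical, and it is compatible with convexity.

Gallager's expurgated bound \cite[Sec.~5.7]{Gallager} and its multi-letter versions \cite{Jelinek} are suprema of affine functions of $R$. Improvements on the expurgated bound are known from algebraic-geometry codes over large alphabets \cite{KTV}, and from structured codes for typewriter channels \cite{DP}. These results do not decide convexity, since a counterexample requires a lower bound at one rate that exceeds the chord between upper bounds at two others. The enumerator form of the expurgated bound for a general codeword distribution appears in \cite[Thm.~7]{SPMMG}.

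Our converses use the bounds of Lov\'asz \cite{Lovasz} and Haemers \cite{Haemers} on the Shannon capacity of a graph. We rely on the phenomenon, discovered by Haemers and amplified by Alon \cite{Alon}, that two graphs can have a larger capacity when used together than when used separately. The use of several primes in Section \ref{sec:deriv} follows Frankl and Wilson \cite{FW}, Alon \cite{Alon}, and Alon and Lubetzky \cite{AL}. The symplectic graph in Section \ref{sec:jump} was studied by Peeters \cite{Peeters}, and its partition into isotropic subspaces was used for entanglement-assisted communication by Leung \emph{et al.} \cite{LMMOR}. Placing code symbols on the edges of a graph goes back to Tanner \cite{Tanner}, and we use expansion in the spirit of \cite{SS,AEL}. What is new here is the design of memoryless channels in which these tools combine to control $E$ from both sides.

\subsection{Contributions}

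Our results are the following.
\begin{itemize}
\item In Section \ref{sec:shapes}, we state that reliability functions can approximate an arbitrary continuous non-increasing shape (Theorem \ref{thm:shape}). Hence convexity fails, even for symmetric channels with no zero transition probabilities (Corollary \ref{cor:nonconvex}).
\item In Section \ref{sec:deriv}, we prove this result. We also show that expurgation by enumerators can exceed Gallager's expurgated bound by an arbitrarily large factor, even when the latter is optimized over all block lengths and codeword distributions.
\item In Section \ref{sec:jump}, we give an explicit DMC for which $E$ has a jump at a rate in $(C_0,C)$ (Theorem \ref{thm:jump}). Such a channel must have $C_0>0$ (Proposition \ref{prop:cont}).
\end{itemize}
Section \ref{sec:bounds} collects the general bounds that are used in both constructions.

\subsection{Notation}

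Vectors indexed by time are written in bold, and $[n]\triangleq\{1,\dots,n\}$. The Hamming distance is $d_H$, the indicator function is $\one\{\cdot\}$, and $\FF_p$ is the field with $p$ elements. The identity and all-ones matrices are $I$ and $J$. Logarithms are natural, and rates are in nats unless bits are specified.

\section{Expurgated and Converse Bounds}\label{sec:bounds}

The three lemmas in this section are known in substance, and we include their short proofs.

Let $P_{\Xv}$ be any distribution on $\Xc^n$, and let $\Xv,\Xvb$ be independent with this distribution. Suppose that the probability of $\Xvb$ falling within distance $nD$ of a given codeword decays as $e^{-nR(D)}$. Under regularity conditions, \cite[Thm.~7]{SPMMG} then gives the exponent
\begin{equation}
\inf_{D\,:\,R(D)\le R}\;D+R(D)-R. \label{eq:source}
\end{equation}
In our application the distances are much larger than the rates, so only the constraint in \eqref{eq:source} and the term $D$ matter. The following simplified form, a bound of Gilbert--Varshamov type, is therefore enough.

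\begin{lem}\label{lem:exp}
If $4M\,\PP[d^n(\Xv,\Xvb)<nD]\le1$, then $P_e(n,M)\le Me^{-nD}$.
\end{lem}
\begin{IEEEproof}
Draw $2M$ codewords independently from $P_{\Xv}$, and define the enumerators
\begin{equation}
N_m\triangleq\sum_{\mb\ne m}\one\big\{d^n(\Xv^{(m)},\Xv^{(\mb)})<nD\big\}.
\end{equation}
We have $\PP[N_m\ge1]\le\EE[N_m]\le\frac12$. Some realization thus has at least $M$ indices with $N_m=0$. Keep $M$ of these and expurgate the rest. Under maximum-likelihood decoding, each pairwise error probability is at most $e^{-d^n(\xv^{(m)},\xv^{(\mb)})}\le e^{-nD}$, and the union bound completes the proof.
\end{IEEEproof}

Each of our converses exhibits two codewords that have a sufficiently likely common output.

\begin{lem}\label{lem:two}
Suppose that two distinct messages have codewords $\xv$ and $\xvb$, and that for each $i\in[n]$ there is a $y_i$ with $W(y_i|x_i)\ge\beta$ and $W(y_i|\xb_i)\ge\beta$. Then the maximal error probability is at least $\beta^n$.
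\end{lem}
\begin{IEEEproof}
The sequence $(y_1,\dots,y_n)$ is decoded incorrectly for at least one of the two messages.
\end{IEEEproof}

Such pairs will be found using the bounds of Haemers \cite{Haemers} and Lov\'asz \cite{Lovasz}, in the following form.

\begin{lem}\label{lem:rank}
Let $\Phi$ be a symmetric matrix with unit diagonal, indexed by a finite set $\Vc$, and let $\theta>0$. Assume that either
\begin{enumerate}
\item $\Phi$ has entries in some field and has rank at most $\theta$; or
\item $\Phi$ is real and $\Phi-J/\theta$ is positive semidefinite.
\end{enumerate}
Then any list of $L>\theta^N$ words in $\Vc^N$ has two entries $\zv,\overline{\zv}$ such that $\Phi(z_i,\zb_i)\ne0$ for all $i\in[N]$.
\end{lem}
\begin{IEEEproof}
Suppose not. Then the words are distinct, and the principal submatrix of $\Phi^{\otimes N}$ that they index is the $L\times L$ identity. In the first case, $L\le\operatorname{rank}\Phi^{\otimes N}\le\theta^N$. In the second case, expanding $(J/\theta+(\Phi-J/\theta))^{\otimes N}$ shows that $\Phi^{\otimes N}-\theta^{-N}J^{\otimes N}$ is positive semidefinite. Evaluating this form at the indicator vector of the list gives $L-\theta^{-N}L^2\ge0$. Both cases contradict $L>\theta^N$.
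\end{IEEEproof}

\section{Graph Ensembles and Their Exponents}\label{sec:shapes}

Both of our constructions couple the letters of a codeword through a directed graph on the time indices. Let $\pi_1,\dots,\pi_\Delta$ be permutations of $[n]$. For each $(i,j)\in[n]\times[\Delta]$, the graph has an \emph{arc} with tail $i$ and head $\pi_j(i)$. Loops and parallel arcs are allowed. Each vertex is the tail of $\Delta$ arcs and the head of $\Delta$ arcs.

A \emph{labeling} $\zv=(z_{i,j})$ assigns an element of a finite set $\Vc$ to each arc. Its \emph{view} at time $i$ is
\begin{equation}
\zv[i]\triangleq\big(z_{i,1},\dots,z_{i,\Delta},\;z_{\pi_1^{-1}(i),1},\dots,z_{\pi_\Delta^{-1}(i),\Delta}\big)\in\Vc^{2\Delta}. \label{eq:view}
\end{equation}
We call the first $\Delta$ positions \emph{out-slots} and the last $\Delta$ positions \emph{in-slots}. The label of an arc appears in exactly two slots: an out-slot at its tail and an in-slot at its head. The view $\zv[i]$ will form all or part of the $i$-th channel input. Since $\Delta$ is fixed, the input alphabet does not depend on $n$. The graph belongs to the code and not to the channel.

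For $S\subseteq[n]$, let $\nu(S)$ be the number of arcs with both ends in $S$.

\begin{lem}\label{lem:graph}
For every $n$, the following hold.
\begin{enumerate}
\item There is a graph with $\Delta=16$ such that $\nu(S)<14|S|$ whenever $0<|S|\le n/2$. Thus more than $2|S|$ arcs have their tail in such a set $S$ and their head outside it.
\item There is a graph with $\Delta=32$ such that $\nu(S)<2|S|$ whenever $0<|S|\le2^{-14}n$.
\end{enumerate}
\end{lem}
\begin{IEEEproof}
See Appendix \ref{app:graph}.
\end{IEEEproof}

Expurgating an ensemble of random labelings of the first graph leads to our first main result. Symmetry is meant in the sense of \cite[Sec.~4.5]{Gallager}: the outputs can be partitioned so that, in each resulting submatrix of $W$, the rows are permutations of each other and so are the columns.

\begin{thm}\label{thm:shape}
Let $f:[0,\infty)\to[0,1]$ be continuous and non-increasing, with $f(r)=0$ for $r\ge1$, and let $\eta\in(0,1)$. There exist a symmetric DMC with $W(y|x)>0$ for all $(x,y)$, and constants $a,b>0$, such that
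\begin{equation}
\Big|\frac{E(ar)}{b}-f(r)\Big|\le\eta\qquad\text{for all }r\ge\eta. \label{eq:shape}
\end{equation}
\end{thm}
\begin{IEEEproof}
See Section \ref{sec:deriv}.
\end{IEEEproof}

\begin{cor}\label{cor:nonconvex}
For every $T\ge1$, there exist a symmetric DMC with strictly positive transition probabilities, rates $0<R_1<R_2$, and $\gamma\in(0,1)$, such that
\begin{equation}
E\big(\gamma R_1+(1-\gamma)R_2\big)>T\big(\gamma E(R_1)+(1-\gamma)E(R_2)\big). \label{eq:nonconvex}
\end{equation}
In particular, the reliability function need not be convex.
\end{cor}
\begin{IEEEproof}
Fix $\eta<1/(3T+1)$. Apply Theorem \ref{thm:shape} to the function that equals $1$ on $[0,1-\eta]$ and decreases linearly to $0$ on $[1-\eta,1]$. Take $R_1=a/2$, $R_2=a$ and $\gamma=2\eta$. The left-hand side of \eqref{eq:nonconvex} is $E(a(1-\eta))\ge(1-\eta)b$. The right-hand side is at most $T\big(2\eta(1+\eta)+(1-2\eta)\eta\big)b=3T\eta b$, which is smaller.
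\end{IEEEproof}

Multiplying the transition probabilities by factors in $[e^{-\xi},e^{\xi}]$ changes $E(R)$ by at most $\xi$. Hence \eqref{eq:nonconvex} holds on a non-empty open set of channels.

The drop in Corollary \ref{cor:nonconvex} is steep, but it is not a jump. The following consequence of a standard puncturing argument shows that jumps are impossible for these channels.

\begin{prop}\label{prop:cont}
Suppose that $C_0=0$, so that $\beta\triangleq\min_{x,\xb}\sum_y\min\{W(y|x),W(y|\xb)\}$ is positive. For $0<R<R'$,
\begin{equation}
E(R')\le E(R)\le\frac{R}{R'}E(R')+\Big(1-\frac{R}{R'}\Big)\log\frac1\beta. \label{eq:cont}
\end{equation}
Consequently, $E$ is finite and continuous on $(0,\infty)$.
\end{prop}
\begin{IEEEproof}
See Appendix \ref{app:cont}.
\end{IEEEproof}

\section{Derivation of the Non-Convex Exponents}\label{sec:deriv}

In this section we prove Theorem \ref{thm:shape}. The channel has an independent state at each use, which is included in the output. Rarer states reveal fewer data symbols. Each input also carries tags, which are of little use for zero-error communication in any one state, but are determined exactly when observed in two different states.

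\subsection{The Channel}

Fix $f$ and $\eta$. We choose the parameters in the following order.
\begin{enumerate}
\item Let $K\ge8/\eta$ be an integer such that $|f(r)-f(r')|\le\eta/2$ whenever $|r-r'|\le3/K$. Set
\begin{equation}
w_k\triangleq f(k/K)\quad(k\in[K]),\qquad w_0\triangleq16K.
\end{equation}
\item Let $v$ be an integer so large that $(\sqrt v,2\sqrt v]$ contains $K$ distinct primes $p_1,\dots,p_K$, and that $q\triangleq2^{\lfloor v/K^2\rfloor}$ satisfies
\begin{equation}
q\ge4(K+1),\qquad q>(v+1)^{64\sqrt v}. \label{eq:q}
\end{equation}
This is possible by the prime number theorem and because $\sqrt v\log(v+1)=o(v)$.
\item Set
\begin{equation}
a\triangleq K\log q,\qquad c\triangleq a+\log(2K)+32v\log2,\qquad b\triangleq\frac{4c}{\eta}. \label{eq:abc}
\end{equation}
\end{enumerate}

An input letter is
\begin{equation}
x=(u_1,\dots,u_K;\,t_1,\dots,t_{32})\in\Xc\triangleq\mathbb{Z}_q^K\times\big(\{0,1\}^v\big)^{32}.
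\end{equation}
We call the $u_j$ \emph{data symbols} and the $t_j$ \emph{tags}. We first define an auxiliary channel $W_0$. It draws a state $k\in[K]$, independently of the input, with probability $\mu_k\triangleq e^{-bw_k}/\sum_{k'=1}^Ke^{-bw_{k'}}$. Since $w_K=0$, the denominator lies in $[1,K]$, and so
\begin{equation}
\frac1Ke^{-bw_k}\le\mu_k\le e^{-bw_k}. \label{eq:mu}
\end{equation}
For each $j\in[32]$ independently, it then draws $t_j'$ uniformly from the words in $\{0,1\}^v$ whose Hamming distance from $t_j$ is a multiple of $p_k$ (possibly zero). The output is
\begin{equation}
y=\big(k;\;u_1,\dots,u_k;\;\{t_1,t_1'\},\dots,\{t_{32},t_{32}'\}\big),
\end{equation}
where the braces denote unordered sets. Let $\Yc$ be the set of all outputs that can arise in this way. The channel of Theorem \ref{thm:shape} is
\begin{equation}
W(y|x)\triangleq(1-\tau)W_0(y|x)+\frac{\tau}{|\Yc|},\qquad\tau\triangleq\frac19e^{-2bw_0}. \label{eq:W}
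\end{equation}
All of its transition probabilities are positive. The group $\mathbb{Z}_q^K\times\FF_2^{32v}$ acts by translation on $\Xc$ and $\Yc$, preserves $W$, and is transitive on $\Xc$. Partitioning $\Yc$ into orbits shows that $W$ is symmetric.

For $k\in[K]$, write $x\sim_k\xb$ if the two letters have the same first $k$ data symbols and $p_k$ divides $d_H(t_j,\tb_j)$ for every $j\in[32]$. Two letters have a common output of $W_0$ with state $k$ if and only if $x\sim_k\xb$. In that case, the output containing the sets $\{t_j,\tb_j\}$ satisfies
\begin{equation}
\min\{W(y|x),W(y|\xb)\}\ge(1-\tau)\mu_k2^{-32v}\ge e^{-bw_k-c}. \label{eq:common}
\end{equation}
To account for the second term in \eqref{eq:W}, we also declare that $x\sim_0\xb$ for all $x,\xb$.

\subsection{Upper Bound Using Rank}

\begin{lem}\label{lem:upper}
If $k\in[K]$ and $R\ge(k+1)\log q$, then $E(R)\le bw_k+c$.
\end{lem}
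\begin{IEEEproof}
Define a matrix over $\FF_{p_k}$, indexed by $\{0,1\}^v$, by
\begin{equation}
\Phi(t,\tb)\triangleq1-d_H(t,\tb)^{p_k-1}.
\end{equation}
By Fermat's little theorem, the entry is $1$ if $p_k$ divides $d_H(t,\tb)$, and is $0$ otherwise. For fixed $\tb$, the distance is an affine function of the bits of $t$. Each column of $\Phi$ is therefore a multilinear polynomial in $t$ of degree less than $p_k$. It follows that
\begin{equation}
\operatorname{rank}\Phi\le\sum_{i<p_k}\binom vi\le(v+1)^{2\sqrt v}\triangleq\theta.
\end{equation}

Consider a code with at least $q^{(k+1)n}$ messages. At least $q^n$ of them have codewords that agree in the first $k$ data symbols at every time. Each codeword contains $32n$ tags, and $q^n>\theta^{32n}$ by \eqref{eq:q}. By Lemma \ref{lem:rank}, two of these messages have codewords with $x_i\sim_k\xb_i$ for all $i$. Lemma \ref{lem:two} and \eqref{eq:common} now show that the maximal error probability is at least $e^{-n(bw_k+c)}$.
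\end{IEEEproof}

\subsection{Lower Bound Using Distance Enumerators}

\begin{lem}\label{lem:lower}
If $\ell\in\{3,\dots,K\}$ and $R\le(\ell-2)\log q$, then $E(R)\ge b(w_\ell-2/K)-c$.
\end{lem}
\begin{IEEEproof}
Take the graph in the first part of Lemma \ref{lem:graph}. To generate a codeword, label the arcs independently and uniformly from $\{0,1\}^v$, and let the tags at time $i$ be the view \eqref{eq:view}. Draw all data symbols uniformly, independently of each other and of the labels. This defines $P_{\Xv}$. We bound the lower tail of $d^n(\Xv,\Xvb)$ and then expurgate.

\emph{Step 1 (Reduction to state sequences).} From \eqref{eq:W}, $\sqrt{W(y|x)}\le\sqrt{W_0(y|x)}+\sqrt{\tau/|\Yc|}$. Multiplying two such bounds, summing over $y$ and applying the Cauchy--Schwarz inequality gives
\begin{equation}
e^{-d(x,\xb)}\le\sum_{k=1}^K\mu_k\one\{x\sim_k\xb\}+2\sqrt\tau+\tau\le\sum_{k=0}^Ke^{-bw_k}\one\{x\sim_k\xb\}, \label{eq:bhat}
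\end{equation}
where the last step uses \eqref{eq:mu} and $3\sqrt\tau=e^{-bw_0}$.

For $\sv\in\{0,\dots,K\}^n$, let $w(\sv)\triangleq\sum_iw_{\sigma_i}$, and write $\xv\sim_{\sv}\xvb$ if $x_i\sim_{\sigma_i}\xb_i$ for all $i$. Taking the product of \eqref{eq:bhat} over time yields
\begin{equation}
e^{-d^n(\xv,\xvb)}\le\sum_{\sv}e^{-bw(\sv)}\one\{\xv\sim_{\sv}\xvb\}.
\end{equation}
Set $D\triangleq b(w_\ell-2/K)-\log(K+1)$. The sum has $(K+1)^n$ terms. Hence $d^n(\xv,\xvb)<nD$ implies that $\xv\sim_{\sv}\xvb$ for some $\sv$ with
\begin{equation}
w(\sv)<n(w_\ell-2/K). \label{eq:cheap}
\end{equation}

\emph{Step 2 (A single state sequence).} We claim that every $\sv$ satisfying \eqref{eq:cheap} has
\begin{equation}
\PP[\Xv\sim_{\sv}\Xvb]\le q^{-n(\ell-1)}. \label{eq:claim}
\end{equation}
Let $S_k\triangleq\{i:\sigma_i=k\}$ and $n_k\triangleq|S_k|$. Since $16Kn_0\le w(\sv)<n$, we have $16n_0<n/K$. Let $k^*$ maximize $n_k$ over $k\in[K]$, and set $n'\triangleq n-n_0-n_{k^*}$. We consider two cases.

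Suppose first that $n'\ge n/K$. Call an arc \emph{mixed} if its two ends have distinct non-zero states. For $k\in[K]\setminus\{k^*\}$ we have $n_k\le n/2$, so at least $2n_k$ arcs leave $S_k$. These arcs are distinct for distinct $k$, since their tails differ. At most $16n_0$ arcs have their head in $S_0$. The number of mixed arcs is thus at least
\begin{equation}
2n'-16n_0\ge n/K.
\end{equation}
Consider a mixed arc whose ends have states $k$ and $k'$. If $\Xv\sim_{\sv}\Xvb$, then the Hamming distance between its labels in the two codewords is divisible by $p_kp_{k'}>v$, so the labels are equal. This has probability $2^{-v}$, independently for different arcs. Since $q^{K^2}\le2^v$, we obtain
\begin{equation}
\PP[\Xv\sim_{\sv}\Xvb]\le2^{-vn/K}\le q^{-Kn},
\end{equation}
which implies \eqref{eq:claim}.

Suppose next that $n'<n/K$. Then $n_{k^*}>n(1-2/K)$, and since $w_{k^*}\le1$,
\begin{equation}
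w(\sv)\ge n_{k^*}w_{k^*}\ge n(w_{k^*}-2/K).
\end{equation}
Comparison with \eqref{eq:cheap} gives $w_{k^*}<w_\ell$. As $f$ is non-increasing, this forces $k^*\ge\ell+1$. The event $\Xv\sim_{\sv}\Xvb$ requires agreement in $k^*n_{k^*}$ specified data symbols, and
\begin{equation}
k^*n_{k^*}\ge n(k^*-2k^*/K)\ge n(k^*-2)\ge n(\ell-1).
\end{equation}
This again gives \eqref{eq:claim}.

\emph{Step 3 (Expurgation).} Let $M=q^{n(\ell-2)}$, so that $M\ge\lceil e^{nR}\rceil$. By Steps 1 and 2, the union bound and \eqref{eq:q},
\begin{equation}
4M\,\PP[d^n(\Xv,\Xvb)<nD]\le4\Big(\frac{K+1}{q}\Big)^n\le1.
\end{equation}
Lemma \ref{lem:exp} gives $P_e(n,M)\le e^{-n(D-a)}$. The result follows because $a+\log(K+1)\le c$.
\end{IEEEproof}

\subsection{Proof of Theorem \ref{thm:shape}}

Fix $r\ge\eta$. Then $ar=Kr\log q$ and $Kr\ge8$. Recall that $c/b=\eta/4$ and $2/K\le\eta/4$.

For the upper bound, let $k\triangleq\min\{\lfloor Kr\rfloor-1,K\}$. Either $|k/K-r|\le2/K$, or $k=K$ and $w_k=0$. In both cases $w_k\le f(r)+\eta/2$. Since $ar\ge(k+1)\log q$, Lemma \ref{lem:upper} gives $E(ar)/b\le f(r)+3\eta/4$.

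For the lower bound, let $\ell\triangleq\lceil Kr\rceil+2$. Then $|\ell/K-r|\le3/K$, so $f(\ell/K)\ge f(r)-\eta/2$. If $\ell\le K$, Lemma \ref{lem:lower} gives
\begin{equation}
\frac{E(ar)}{b}\ge f(r)-\frac\eta2-\frac2K-\frac cb\ge f(r)-\eta.
\end{equation}
If $\ell>K$, then $f(\ell/K)=0$, so $f(r)\le\eta/2$, and the same inequality follows from $E\ge0$. This proves \eqref{eq:shape}. \hfill$\blacksquare$

\subsection{Comparison of Techniques}

Optimizing Gallager's expurgated bound over all block lengths and all codeword distributions gives
\begin{equation}
E_{\mathrm G}(R)\triangleq\sup_{n,\;P_{\Xv},\;\rho\ge1}\;-\frac\rho n\log\EE\Big[e^{-d^n(\Xv,\Xvb)/\rho}\Big]-\rho R.
\end{equation}
The supremum includes the ensemble of Lemma \ref{lem:lower}. However, $E_{\mathrm G}$ is convex and satisfies $E_{\mathrm G}\le E$. At the intermediate rate in Corollary \ref{cor:nonconvex}, any function with these two properties is smaller than $E(R)/T$. At the same rate, Lemma \ref{lem:exp} attains $E(R)$ to within a factor of $(1-\eta)/(1+\eta)$.

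It was observed in \cite[Sec.~IV-D]{SPMMG} that enumeration can improve on Gallager's analysis for a given ensemble. The present example shows that the improvement can survive the optimization of the ensemble, and that it can be by an arbitrarily large factor.

\subsection{Connections with Statistical Mechanics}

The following interpretation is not needed in the proofs. The sequence $\sv$ can be viewed as a configuration of a ferromagnetic Potts model on the graph, in which each mixed arc costs an energy of $v\log2$. On a path, or on a disjoint union of short blocks, two phases can each occupy a constant fraction of the vertices at a negligible interface cost. Such coexistence replaces a curve by its convex envelope. On an expander, the interface between two such phases has size proportional to $n$. Only nearly pure phases then contribute, and the phase $k$ contributes the point $(k/K,f(k/K))$, whether or not that point lies on the convex envelope of $f$.

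\section{A Jump Above the Zero-Error Capacity}\label{sec:jump}

Lemmas \ref{lem:upper} and \ref{lem:lower} leave a small gap in rate. To exhibit a discontinuity, the code must attain exactly the rate at which the converse takes effect. We achieve this by taking \emph{all} labelings as codewords, so that only bad graphs are expurgated and no rate is lost.

\subsection{Preliminary Definitions}

Let $\Vc\triangleq\FF_{16}^2\setminus\{0\}$, which has $255$ elements. For $z=(z_1,z_2)$ and $\zb=(\zb_1,\zb_2)$, define
\begin{equation}
\langle z,\zb\rangle\triangleq\operatorname{Tr}(z_1\zb_2+z_2\zb_1)\in\FF_2,
\end{equation}
where $\operatorname{Tr}$ is the trace from $\FF_{16}$ to $\FF_2$. This is a non-degenerate symmetric bilinear form on an $8$-dimensional space over $\FF_2$.

The one-dimensional $\FF_{16}$-subspaces partition $\Vc$ into $17$ \emph{lines} of $15$ points each. Number the lines, and the points within each line, arbitrarily. Each $z\in\Vc$ is then determined by its line $\lambda(z)\in[17]$ and its index $\iota(z)\in[15]$. Since the characteristic is two,
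\begin{equation}
\lambda(z)=\lambda(\zb)\implies\langle z,\zb\rangle=0. \label{eq:iso}
\end{equation}

\begin{lem}\label{lem:symp}
For every $N\ge1$, the following hold.
\begin{enumerate}
\item Any list of more than $15^N$ words in $\Vc^N$ has two entries such that, in every position, $z_i=\zb_i$ or $\langle z_i,\zb_i\rangle=1$.
\item Any list of more than $9^N$ words in $\Vc^N$ has two entries such that, in every position, $\langle z_i,\zb_i\rangle=0$.
\end{enumerate}
\end{lem}
\begin{IEEEproof}
Let $G$ be the real matrix with entries $\one\{\langle z,\zb\rangle=1\}$. It has zero diagonal and row sums $128$. Two distinct elements $z,\zb$ of $\Vc$ are linearly independent over $\FF_2$, so exactly $64$ points $z'$ satisfy $\langle z,z'\rangle=\langle\zb,z'\rangle=1$. Hence $G^2=64(I+J)$, and the eigenvalues of $G$ on the orthogonal complement of the all-ones vector are $\pm8$.

Set $\Phi=I+G/8$. Then $\Phi-J/15$ has eigenvalue $17-255/15=0$ on the all-ones vector, and eigenvalues $0$ or $2$ on its orthogonal complement. The first claim follows from the second case of Lemma \ref{lem:rank}.

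For the second claim, apply the first case of Lemma \ref{lem:rank} to the matrix $1+\langle z,\zb\rangle$ over $\FF_2$. It has unit diagonal and rank at most $1+8=9$.
\end{IEEEproof}

The input alphabet is $\Xc\triangleq\Vc^{64}$, viewed as $32$ out-slots followed by $32$ in-slots. Identify $\Vc$ with a subset of $\FF_{256}$ in any way, and fix distinct $\alpha_1,\dots,\alpha_{64}\in\FF_{256}$. The \emph{syndrome} of a letter $x=(x^{1},\dots,x^{64})$, where superscripts index the slots, is
\begin{equation}
h(x)\triangleq\sum_{j=1}^{64}x^{j}\,(1,\alpha_j,\alpha_j^2)\in\FF_{256}^3.
\end{equation}
Any three of the vectors $(1,\alpha_j,\alpha_j^2)$ are linearly independent, and therefore
\begin{equation}
x\ne\xb\text{ and }h(x)=h(\xb)\implies x\text{ and }\xb\text{ differ in at least four slots}. \label{eq:four}
\end{equation}

The channel $W_\epsilon$ draws a state independently of the input. The state is $\sA$ with probability $1-\epsilon$ and $\sB$ with probability $\epsilon$. The output consists of the state and the following information.
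\begin{center}
\begin{tabular}{c|c|c|c}
State & Each out-slot, with content $z$ & Each in-slot, with content $z$ & In addition\\\hline
$\sA$ & the set $\{z,Z_1\}$ & the line $\lambda(z)$ & nothing\\
$\sB$ & the index $\iota(z)$ & the set $\{z,Z_0\}$ & the syndrome $h(x)$
\end{tabular}
\end{center}
Here $Z_s$ is uniform on $\{z'\in\Vc:\langle z,z'\rangle=s\}$ and is drawn independently for each slot, and the sets are unordered. There are $128$ choices for $Z_1$ and $127$ for $Z_0$.

Two distinct contents $z,\zb$ of a slot can produce the same observation exactly under the following conditions:
\begin{equation}
\begin{array}{c|cc}
 & \text{out-slot} & \text{in-slot}\\\hline
\sA & \langle z,\zb\rangle=1 & \lambda(z)=\lambda(\zb)\\
\sB & \iota(z)=\iota(\zb) & \langle z,\zb\rangle=0
\end{array} \label{eq:table}
\end{equation}
Finally, we define the rates
\begin{equation}
R^*\triangleq32\log255,\qquad R^-\triangleq32\log135+3\log256,
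\end{equation}
which are approximately $255.8$ and $250.5$ bits respectively.

\subsection{Statement of the Result}

\begin{thm}\label{thm:jump}
For $0<\epsilon\le\frac14$, the channel $W_\epsilon$ satisfies $C_0\le R^-<R^*<C$, and
\begin{align}
E(R)&\le\log\frac1\epsilon+224\log2 &&\text{for }R>R^-, \label{eq:j1}\\
E(R)&\ge2^{-14}\log\frac1\epsilon-\log2 &&\text{for }R\le R^*, \label{eq:j2}\\
E(R)&\le225\log2 &&\text{for }R>R^*. \label{eq:j3}
\end{align}
In particular, if $\log\frac1\epsilon\ge2^{22}\log2$, then $E$ is finite and positive in a neighborhood of $R^*$, and is discontinuous at $R^*$. The ratio of its left and right limits at $R^*$ tends to infinity as $\epsilon\to0$.
\end{thm}

\subsection{Proof of Theorem \ref{thm:jump}}

\subsubsection*{Step 1 (Upper bounds)}
If $R>R^*$, a code of rate $R$ has more than $17^{32n}\,15^{32n}$ messages. More than $15^{32n}$ of them have codewords that agree in the lines of all $32n$ in-slots. By the first part of Lemma \ref{lem:symp}, two of these satisfy $z=\zb$ or $\langle z,\zb\rangle=1$ in every out-slot. At each time, the two letters then have a common output with state $\sA$, whose probability under each is
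\begin{equation}
(1-\epsilon)128^{-32}\ge2^{-225}.
\end{equation}
Lemma \ref{lem:two} gives \eqref{eq:j3}.

If $R>R^-$, a code of rate $R$ has more than $15^{32n}\,256^{3n}\,9^{32n}$ messages. More than $9^{32n}$ of them have codewords that agree in the indices of all out-slots and in all $n$ syndromes. By the second part of Lemma \ref{lem:symp}, two of these satisfy $\langle z,\zb\rangle=0$ in every in-slot. At each time, the two letters then have a common output with state $\sB$, whose probability under each is $\epsilon\,127^{-32}\ge\epsilon\,2^{-224}$. Lemma \ref{lem:two} gives \eqref{eq:j1}. In particular, no such code has zero error probability, so $C_0\le R^-$.

\subsubsection*{Step 2 (Lower bound)}
Take the graph in the second part of Lemma \ref{lem:graph}. Let the messages be all labelings $\zv$ of its $32n$ arcs by elements of $\Vc$, and transmit the view $\zv[i]$ at time $i$. There are exactly $255^{32n}=e^{nR^*}$ messages. The decoder selects any message under which the received sequence has positive probability.

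Suppose that an output $\yv$ has positive probability under two distinct labelings. We claim that more than $2^{-14}n$ of its states equal $\sB$. Let $F$ be the non-empty set of arcs on which the labelings differ, and let $S$ be the set of ends of these arcs.

Consider an arc in $F$, with labels $z\ne\zb$. The out-slot condition in \eqref{eq:table} holds for the state at its tail, and the in-slot condition holds for the state at its head. By \eqref{eq:iso}, both in-slot conditions imply $\langle z,\zb\rangle=0$. The state at the tail is therefore not $\sA$, so it is $\sB$ and $\iota(z)=\iota(\zb)$. Since $z\ne\zb$, it follows that $\lambda(z)\ne\lambda(\zb)$, so the state at the head is also $\sB$. Thus every time in $S$ has state $\sB$.

At each time in $S$, the two input letters are distinct. They have the same syndrome, because the syndrome is part of the output in state $\sB$. By \eqref{eq:four}, they differ in at least four slots. The total number of slots in which the two codewords differ is exactly $2|F|$. Hence $2|F|\ge4|S|$, and so
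\begin{equation}
\nu(S)\ge|F|\ge2|S|.
\end{equation}
Lemma \ref{lem:graph} now gives $|S|>2^{-14}n$, proving the claim.

An error can thus occur only if more than $2^{-14}n$ states equal $\sB$. There are at most $2^n$ such state sequences, and each has probability at most $\epsilon^{2^{-14}n}$. We conclude that
\begin{equation}
P_e\big(n,255^{32n}\big)\le2^n\epsilon^{2^{-14}n},
\end{equation}
which gives \eqref{eq:j2}.

\subsubsection*{Step 3 (Location and size of the jump)}
Since $(17/9)^4>8$, we have $(255/135)^{32}>2^{24}=256^3$, and hence $R^-<R^*$.

Under the uniform input distribution and state $\sA$, each out-slot conveys $\log(255/2)$ nats and each in-slot conveys $\log17$ nats. The state is independent of the input and is part of the output, so
\begin{equation}
C\ge\frac34\cdot32\log\frac{17\cdot255}{2}>32\log255=R^*,
\end{equation}
where we used $(17\cdot255/2)^3>10^{10}>255^4$.

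The function $E$ is positive below capacity \cite[Sec.~5.6]{Gallager}, and is finite above $R^-$ by \eqref{eq:j1}. If $\log\frac1\epsilon\ge2^{22}\log2$, then \eqref{eq:j2} and \eqref{eq:j3} give
\begin{equation}
\lim_{R\uparrow R^*}E(R)\ge255\log2>225\log2\ge\lim_{R\downarrow R^*}E(R).
\end{equation}
The final assertion holds because the bound in \eqref{eq:j2} diverges as $\epsilon\to0$, while the bound in \eqref{eq:j3} does not depend on $\epsilon$. \hfill$\blacksquare$

\section{Discussion and Conclusion}

The reliability function of a DMC need not be convex. Up to a scaling of the axes, and away from zero rate, it can approximate any continuous non-increasing shape, even for symmetric channels with positive transition probabilities. It is continuous when $C_0=0$, but when $C_0>0$ it can jump at a rate in $(C_0,C)$. It follows that no formula of the type $\sup_\rho\{F(\rho)-\rho R\}$, single-letter or multi-letter, describes the reliability function of every DMC.

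Our channels have very large alphabets and very small transition probabilities, and we have not tried to optimize the constants. The results do not decide convexity for the binary symmetric channel or the Gaussian channel. We also leave open the smallest input alphabet for which convexity fails, and how many jumps a single reliability function can have.

\appendices

\section{Proof of Lemma \ref{lem:graph}}\label{app:graph}

We use the standard first-moment argument for expanders (see, e.g., \cite{HLW}). Draw $\pi_1,\dots,\pi_\Delta$ independently and uniformly. Fix a set $S$ of size $s\ge1$, and write $\xi\triangleq s/n$. A uniform permutation maps $m\le s$ specified points into $S$ with probability $\prod_{i=0}^{m-1}\frac{s-i}{n-i}\le\xi^m$. By independence, any $m$ specified arcs with tails in $S$ all have their heads in $S$ with probability at most $\xi^m$.

There are $\Delta s$ arcs with tails in $S$. For an integer $\kappa\le\Delta$, the expected number of sets of size $s$ with $\nu(S)\ge\kappa s$ is therefore at most
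\begin{equation}
\binom ns\binom{\Delta s}{\kappa s}\xi^{\kappa s}\le\Big(\frac e\xi\Big)^s\binom{\Delta s}{\kappa s}\xi^{\kappa s}. \label{eq:first}
\end{equation}

For $(\Delta,\kappa)=(16,14)$, we use $\binom{16s}{14s}=\binom{16s}{2s}\le(8e)^{2s}$. Then \eqref{eq:first} is at most $(64e^3\xi^{13})^s$, which is at most $(e^3/128)^s$ when $\xi\le\frac12$.

For $(\Delta,\kappa)=(32,2)$, we use $\binom{32s}{2s}\le(16e)^{2s}$. Then \eqref{eq:first} is at most $(256e^3\xi)^s$, which is at most $(e^3/64)^s$ when $\xi\le2^{-14}$.

Since $e^3/64<\frac13$, in each case the expected total number of offending sets is less than $\sum_{s\ge1}3^{-s}=\frac12$. Some choice of the permutations therefore has none.

\section{Proof of Proposition \ref{prop:cont}}\label{app:cont}

Let $\overline P_e(n,M)$ be the smallest average error probability of a code with $M$ messages and length $n$. We first show that, for $1\le n'<n$,
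\begin{equation}
\overline P_e(n,M)\ge\tfrac12\beta^{n-n'}\,\overline P_e(n',M). \label{eq:punct}
\end{equation}
The average error probability of a codebook under maximum-likelihood decoding is
\begin{equation}
\frac1M\sum_{\yv}\Big(\sum_mW^n(\yv|\xv^{(m)})-\max_mW^n(\yv|\xv^{(m)})\Big). \label{eq:ml}
\end{equation}
Write $\yv=(\yv',\yv'')$, where $\yv'$ has length $n'$. For fixed $\yv'$, order the messages so that their likelihoods for $\yv'$ satisfy $L_1\ge L_2\ge\cdots$. Let $V_m(\yv'')$ be the corresponding likelihoods for $\yv''$.

Each pair of messages $\{2j-1,2j\}$ contains a message other than a fixed maximizer in \eqref{eq:ml}. The bracket in \eqref{eq:ml} is thus at least
\begin{equation}
\sum_{j\le M/2}L_{2j}\min\{V_{2j-1}(\yv''),V_{2j}(\yv'')\}.
\end{equation}
The minimum of two products of non-negative factors is at least the product of the factorwise minima. Summing over $\yv''$ therefore gives at least
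\begin{equation}
\beta^{n-n'}\sum_{j\le M/2}L_{2j}\ge\tfrac12\beta^{n-n'}\sum_{m\ge2}L_m.
\end{equation}
The last sum is the bracket in \eqref{eq:ml} for the codebook punctured to length $n'$. Summing over $\yv'$ proves \eqref{eq:punct}.

Now take $M=\lceil e^{nR}\rceil$ and $n'=\lfloor(nR-\log2)/R'\rfloor$, with $n$ large, so that $\lceil e^{n'R'}\rceil\le\lceil M/2\rceil$. Keeping the better half of the messages shows that $P_e(n',\lceil M/2\rceil)\le2\overline P_e(n',M)$. Together with \eqref{eq:punct} and $P_e\ge\overline P_e$, this gives
\begin{equation}
P_e\big(n,\lceil e^{nR}\rceil\big)\ge\tfrac14\beta^{n-n'}P_e\big(n',\lceil e^{n'R'}\rceil\big).
\end{equation}
Since $n'/n\to R/R'$, the second inequality in \eqref{eq:cont} follows. The first is monotonicity.

Finally, $E(R')=0$ for $R'>\log|\Xc|$, since two messages must then share a codeword. Hence \eqref{eq:cont} shows that $E$ is finite. It then also gives $0\le E(R)-E(R')\le(1-R/R')\log\frac1\beta$ for all $0<R<R'$, which proves continuity.

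\end{document}
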